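\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\usepackage[top=2.5cm,bottom=2.5cm,left=2.5cm,right=2.5cm]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lm}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\def\Z{\mathbb Z}
\def\Q{\mathbb Q}
\def\R{\mathbb R}
\def\C{\mathbb C}
\def\m{\mathrm m}
\def\Lcal{\mathcal L}
\def\Fcal{\mathcal F}
\def\eps{\varepsilon}
\DeclareMathOperator{\arsinh}{arsinh}

\begin{document}

\title{The least Mahler measure of nonreciprocal polynomials in three variables}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Mahler measure, nonreciprocal polynomials, Newton polytopes, derived sets.}
\subjclass[2020]{Primary: 11R06; Secondary: 11C08, 52B20}

\begin{abstract}
We prove that an irreducible nonreciprocal integer polynomial whose Newton polytope has dimension at least three has logarithmic Mahler measure at least $\m(1+x+y+z)=7\zeta(3)/2\pi^2$. We deduce that this number is the least element of the second derived set of the measures of nonreciprocal algebraic numbers. This answers a question going back to Boyd. The proof combines the geometry of the Newton polytope with inequalities of the type introduced by Smyth and Schinzel.
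\end{abstract}

\maketitle

\section*{Introduction}

For a nonzero $P\in\C[x_1^{\pm1},\dots,x_n^{\pm1}]$, the logarithmic Mahler measure is the mean value
\[
\m(P)=\int_{[0,1]^n}\log|P(e^{2\pi i t_1},\dots,e^{2\pi i t_n})|\,dt_1\cdots dt_n ,
\]
and we put $M(P)=e^{\m(P)}$. Write $P^*=P(x_1^{-1},\dots,x_n^{-1})$. A polynomial with integer coefficients is \textit{reciprocal} if $P^*/P$ is a monomial up to sign. Lehmer asked whether the positive measures of integer polynomials are bounded away from $0$. In 1971, Smyth settled the nonreciprocal case.

\begin{thm}[{\cite{Smy71}}]\label{smyth}
If $P\in\Z[x^{\pm1}]$ is nonreciprocal, then $\m(P)\ge\m(x^3-x-1)=0.2811\dots$
\end{thm}

This gives the least element of the set
\[
\Lcal=\{\m(P): P\in\Z[x]\text{ irreducible and nonreciprocal}\}.
\]
It is an isolated point of $\Lcal$ (see \cite{DD04}, \cite{Smy08}). Denote by $\Lcal'$ the set of limit points of $\Lcal$, and by $\Lcal''$ the set of limit points of $\Lcal'$. For the set of Pisot numbers, the least elements of the first two derived sets are known to be $(1+\sqrt5)/2$ and $2$, by work of Dufresnoy--Pisot and Grandet-Hugot (see \cite{Ber92}).

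In 1981, Boyd \cite{Boy81} raised the corresponding problem for Mahler measures. Measures in several variables are limits of measures in one variable (\cite{Boy81}, \cite{Law83}), and the candidates for the least elements of $\Lcal'$ and $\Lcal''$ are the measures of linear forms. These were evaluated by Smyth (see \cite{Boy81}, \cite{Smy81b}):
\begin{equation}\label{mu}
\m(1+x+y)=L'(\chi_{-3},-1)=0.3230\dots,\qquad
\mu:=\m(1+x+y+z)=\frac{7\zeta(3)}{2\pi^2}=0.4262\dots
\end{equation}
Numerical searches for small limit points can be found in \cite{BM05}.

In this article we treat three variables and the second derived set. Our main theorem is the sharp analogue of Theorem \ref{smyth} in dimension three.

\begin{thm}\label{main}
Let $P\in\Z[x_1^{\pm1},\dots,x_n^{\pm1}]$ be irreducible and nonreciprocal, with Newton polytope of dimension at least $3$. Then
\[
\m(P)\ge \m(1+x+y+z)=\frac{7\zeta(3)}{2\pi^2}.
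\]
More generally, this holds for every nonzero $P\in\Z[x_1^{\pm1},\dots,x_n^{\pm1}]$ such that $P^*/P$ is not a monomial times a rational function of two monomials.
\end{thm}

From it we obtain the answer to Boyd's problem for $\Lcal''$.

\begin{thm}\label{derived}
The least element of $\Lcal''$ is $7\zeta(3)/2\pi^2$.
\end{thm}

Let us describe the proof of Theorem \ref{main}. The measure of a polynomial is bounded below in terms of any two opposite faces of its Newton polytope. By iterating this bound, we show that the Newton polytope of a counterexample in three variables must be a zonotope. The polytope alone then gives no information, since products of binomials have measure $0$. We use integrality to show that $P$ and $P^*$, suitably normalized, agree on every proper face. Their difference is then supported in the interior of the polytope, and this forces $\m(P)>0.43$.

Two of our tools are adaptations of classical arguments. Proposition \ref{pick} is the comparison of Blaschke products with which Smyth's proof \cite{Smy71} begins, carried out with parameters. Lemma \ref{aux} is an auxiliary polynomial inequality in the manner of Schinzel \cite{Sch73} and Zagier \cite{Zag93}. The proof of Theorem \ref{derived} also uses Lawton's limit theorem and a theorem of Bombieri and Zannier on common zeros of lacunary polynomials.

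There are five sections, the first three of which are preparatory. Section \ref{S1} concerns initial forms and Newton polytopes. Section \ref{S2} contains the two inequalities just mentioned and the numerical estimates that we need. In Section \ref{S3}, we study the polynomials in one and two variables that will occur as faces. We prove Theorem \ref{main} in Sections \ref{S41}--\ref{S43} and Theorem \ref{derived} in Sections \ref{S44}--\ref{S45}. Finally, Section \ref{S5} gives examples, including some to which our theorem does not apply.

\section{Newton polytopes}\label{S1}

\subsection{Initial forms}
By a polynomial we mean a nonzero Laurent polynomial. Integrals without limits are taken over the unit torus in all the variables that appear, with the Haar probability measure. We write $|A|=|B|$ if this holds identically on the torus, and $|A|\ne|B|$ otherwise. For integer polynomials, $|A|=|B|$ means $AA^*=BB^*$. Divisibility is understood in the factorial ring $\Z[x_1^{\pm1},\dots,x_n^{\pm1}]$, and $f\sim g$ means that $f/g$ is a monomial up to sign. We set
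\[
h(A,B):=\int\log\max(|A|,|B|)=\m(A+zB),
\]
where $z$ is a new variable; the second equality is Jensen's formula. The letters $s,s',t$ will also be used for new variables.

Let $\Delta(P)$ be the Newton polytope of $P$. For $v\in\R^n$ and a polytope $\Delta$, let $\Delta_v$ be the face on which $\langle v,\cdot\rangle$ is maximal. The \textit{initial form} $P_v$ is the sum of the terms of $P$ with exponent in $\Delta(P)_v$. The \textit{width} $\omega_P(v)$ is the length of the interval $\langle v,\Delta(P)\rangle$. Initial forms are multiplicative, so they extend to rational functions. We have
\begin{equation}\label{initial}
(P^*)_v=(P_{-v})^*,\qquad\qquad P_{v'}=(P_v)_{v'}\quad\text{for all $v'$ close enough to $v$}.
\end{equation}
After dividing by monomials, we regard initial forms on parallel faces as polynomials in the same, smaller, set of variables. The \textit{span} of a polynomial in one variable is the length of its Newton segment.

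If $f=A/B$ is in lowest terms, we put $\dim f=\dim\Delta(AB)$. This is the least $d$ such that $f$ is a monomial times a rational function of $d$ monomials. Thus $\dim f_v<n$ for $v\neq0$. If $\dim f\le1$, then every initial form of $f$ is either $f$ or a constant multiple of a monomial.

\begin{lm}\label{algebra}
Let $A,B$ be integer polynomials.
\begin{enumerate}
\item[(a)] If $|A|=|B|$, then $A/B\sim D^*/D$ for a divisor $D$ of $B$ which is coprime to $D^*$. All irreducible factors of $D$ are nonreciprocal.
\item[(b)] Suppose that $A,B$ have two variables, $|A|\ne|B|$ and $\dim(B/A)=2$. Then $P=A+zB$ satisfies $\dim(P^*/P)=3$.
\end{enumerate}
\end{lm}

\begin{proof}
(a) Write $A/B=S/D$ in lowest terms. From $SS^*=DD^*$ we get $S\mid D^*$ and $D\mid S^*$, so $S\sim D^*$.

(b) Write $P=GP_1$, where $G=\gcd(A,B)$ and $P_1=A_1+zB_1$. Then $P_1$ is irreducible of dimension $3$. It is nonreciprocal, since $P_1^*\sim P_1$ would give $A_1\sim B_1^*$ and $|A|=|B|$. Hence $P_1$ does not divide $P^*=G^*P_1^*$.
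\end{proof}

\subsection{Opposite faces}
Part (a) of the next lemma is classical (cf.\ \cite{Smy81a}).

\begin{lm}\label{slice}
The following hold for polynomials with complex coefficients.
\begin{enumerate}
\item[(a)] For every $v$, we have $\m(P)\ge h(P_v,P_{-v})\ge\m(P_v)$.
\item[(b)] If $\omega_A(u)>\omega_B(u)$, then $h(A,B)\ge\m(A_u+sA_{-u}+tB_u)$.
\item[(c)] Let $F_1,F_2,F_3$ be polynomials in one variable with spans $\ell_1\ge\ell_2\ge\ell_3$, highest coefficients $f_i$ and lowest coefficients $f_i'$. Then
\[
\m(F_1+sF_2+tF_3)\ge
\begin{cases}
\m(f_1+f_2s+f_1's'+f_3t)&\text{if }\ell_1>\ell_2,\\
h(f_1+f_2s+f_1's'+f_2'ss',\,f_3)&\text{if }\ell_1=\ell_2>\ell_3.
\end{cases}
\]
\end{enumerate}
\end{lm}

\begin{proof}
(a) We may replace $v$ by a rational vector defining the same two faces, and then assume that it is a coordinate vector. For a polynomial $p$ in one variable, $M(p)$ is at least the modulus of each extreme coefficient. We integrate this over the other variables.

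(b) Choose $\lambda$ such that the initial form of $A+tB$ for $(u,\lambda)$ is $A_u+tB_u$. The initial form for $(-u,-\lambda)$ is then $A_{-u}$, and we apply (a).

(c) Multiplying $s$ and $t$ by powers of the variable, we may assume that the $F_i$ have the same highest exponent. We then apply (a) to this variable.
\end{proof}

By (a), every coefficient of $P$ at a vertex of $\Delta(P)$ has modulus at most $M(P)$. So integer polynomials have nonnegative measure, and passing to a factor or to an initial form does not increase the measure. If an integer polynomial has measure less than $\log2$, its vertex coefficients are $\pm1$. We use these facts without further mention.

\subsection{Nested polytopes}

\begin{lm}\label{nested}
Let $\Delta'$ be a polytope contained in the interior of a polytope $\Delta\subset\R^d$. Then $\Delta$ has a facet $\Delta_v$ whose relative interior contains a translate of $\Delta'_v$. In particular, if $d=2$, then $\Delta'_v$ is shorter than $\Delta_v$.
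\end{lm}

\begin{proof}
The set $K=\{a: a+\Delta'\subset\Delta\}$ is bounded and contains a neighbourhood of $0$. It is defined by the inequalities $\langle v,a\rangle\le\max\langle v,\Delta\rangle-\max\langle v,\Delta'\rangle$, where $v$ runs through the facet normals of $\Delta$. One of them defines a facet $K_v$ of $K$. Then $K_v+\Delta'_v\subset\Delta_v$, and we translate by a relative interior point of $K_v$.
\end{proof}

\begin{lm}\label{interior}
Let $P$ be a nonreciprocal integer polynomial in $n\ge2$ variables such that $(P^*/P)_v\sim1$ for all $v\ne0$. Then there is $V\sim P^*$ with $V\ne P$ and $V_v=P_v$ for all $v\ne0$. The polytope $\Delta(V-P)$ lies in the interior of $\Delta(P)$.
\end{lm}

\begin{proof}
By \eqref{initial}, the signed monomial $(P^*/P)_v$ is locally constant on the connected set $\R^n\setminus\{0\}$. Let $V$ be the quotient of $P^*$ by this monomial. Then $V_v=P_v$, so $\max\langle v,\Delta(V-P)\rangle<\max\langle v,\Delta(P)\rangle$ for all $v\ne0$.
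\end{proof}

\section{Inequalities of Smyth and Schinzel type}\label{S2}

\subsection{Polynomials with the same modulus}
We put $\varphi(r)=\arsinh(r/4)$ and
\[
\Phi(A,B):=\m(A)+\int\varphi(|B/A|).
\]
The function $\xi\mapsto\varphi(e^\xi)$ tends to $0$ at $-\infty$, and its derivative increases from $0$ to $1$. Hence there is a probability measure $\nu$ on $(0,\infty)$ with $\varphi(r)=\int_0^\infty\log^+(\tau r)\,d\nu(\tau)$. This representation and Jensen's inequality give, respectively,
\begin{align}
\Phi(A,B)&=\int_0^\infty h(A,\tau B)\,d\nu(\tau),\label{average}\\
\Phi(A,B)&\ge\m(A)+\varphi\big(e^{\m(B)-\m(A)}\big).\label{jensen}
\end{align}
Formula \eqref{average} allows us to apply Lemma \ref{slice} to $\Phi$.

\begin{prop}\label{pick}
Let $U\ne V$ be polynomials with $|U|=|V|$, and suppose that $U_v=V_v$. Then
\[
\m(U)\ge\Phi\big(U_v,(V-U)_v\big).
\]
\end{prop}

\begin{proof}
We may take $v$ rational. After a monomial change of variables and division by a monomial, we have
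\[
U=U_0(x)+U_1(x)y+\cdots,\qquad V-U=Q(x)y^k+O(y^{k+1}),\qquad k\ge1,
\]
where $U_v=U_0$ and $(V-U)_v=Qy^k$. Fix $x$ on the torus with $U_0(x)\ne0$. Let $p(y)$ be a polynomial with the same modulus as $U(x,y)$ on $|y|=1$ and no zero in $|y|<1$, so that $|p(0)|=M(U(x,\cdot))$. The functions $f=V(x,\cdot)/p$ and $g=U(x,\cdot)/p$ are holomorphic and bounded by $1$ in the unit disc. Their common value at $0$ has modulus $\gamma=|U_0(x)/p(0)|$. By Wiener's inequality, their Taylor coefficients satisfy $|f_k|,|g_k|\le1-\gamma^2$. Therefore
\[
\gamma\,|Q(x)/U_0(x)|=|f_k-g_k|\le2(1-\gamma^2).
\]
This says that $|Q(x)/U_0(x)|\le4\sinh\log(1/\gamma)$, that is,
\[
\m(U(x,\cdot))\ge\log|U_0(x)|+\varphi(|Q(x)/U_0(x)|).
\]
It remains to integrate over $x$.
\end{proof}

\begin{cor}\label{gain}
Let $P$ be an integer polynomial in $n$ variables with $\dim(P^*/P)=n$. Suppose that $|P_v|=|P_{-v}|$ and $\m(P_v)\ge c\ge0$ for some $v\ne0$. Then $\m(P)\ge c+\varphi(e^{-2c})$.
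\end{cor}

\begin{proof}
Take $U=P\cdot(P^*)_v$ and $V=P^*\cdot P_v$. These are distinct, because $\dim(P^*/P)_v<n$. Proposition \ref{pick} and \eqref{jensen} give $\m(P)+\m(P_v)\ge2\m(P_v)+\varphi(e^{-2\m(P_v)})$. The function $c+\varphi(e^{-2c})$ is increasing for $c\ge0$.
\end{proof}

The bound in Corollary \ref{gain} exceeds $0.42$ for $c=0.28$, and it exceeds $0.43>\mu$ for $c=0.3$.

\subsection{Polynomials with different moduli}

\begin{lm}\label{aux}
Let $A,B$ be integer polynomials with $F:=AA^*-BB^*\ne0$, and put $X=e^{2h(A,B)}$. Then
\begin{equation}\label{quadratic}
X^2\ge X\,M(F)+M(A)^2M(B)^2,\qquad 2X\ge M(F)+M(A^2-B^2).
\end{equation}
If moreover $h(A,B)\le\mu$, then
\begin{enumerate}
\item[(a)] $M(F)<2$ and $M(A^2-B^2)<4$,
\item[(b)] $\m(A)+\m(B)<0.58$,
\item[(c)] at least one of $\m(A),\m(B),\m(F)$ is less than $0.28$.
\end{enumerate}
\end{lm}

\begin{proof}
Put $a=\max(|A|,|B|)^2$ and $b=\min(|A|,|B|)^2$. On the torus we have $|F|=a-b$, so
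\[
a^2=a|F|+|AB|^2,\qquad 2a\ge|F|+|A^2-B^2|.
\]
Now \eqref{quadratic} follows from the superadditivity of the geometric mean. If $h(A,B)\le\mu$, then $1\le X<2.346$. We obtain (a) from $X-1/X<2$ and $2X<5$. We obtain (b) from $X^2-X<3.16<e^{1.16}$, and (c) from $X^2-e^{0.28}X<2.5<e^{1.12}$.
\end{proof}

\begin{cor}\label{heavy}
Let $P$ be an integer polynomial in three variables with $\dim(P^*/P)=3$. If $\m(P_v)\ge0.3$ and $\m(P_{-v})\ge0.28$ for some $v\ne0$, then $\m(P)>\mu$.
\end{cor}

\begin{proof}
If $|P_v|=|P_{-v}|$, apply Corollary \ref{gain}. Otherwise, apply Lemma \ref{slice}(a) and Lemma \ref{aux}(b).
\end{proof}

\subsection{Some integrals}

\begin{lm}\label{integrals}
\begin{enumerate}
\item[(a)] The integral $\int\varphi(r/|1+x|)$ exceeds $0.33$ for $r=1$, and it exceeds $0.21$ for $r=e^{-0.6}$.
\item[(b)] If $E=\pm1\pm x\pm y\pm xy$, with any signs, then $h(E,1)>0.43$ and $\Phi(E,1)>0.43$.
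\end{enumerate}
\end{lm}

\begin{proof}
Let $\psi(r)=\int_0^r\arsinh(1/\xi)\,d\xi=r\arsinh(1/r)+\arsinh r$. The function $\psi(r)-\log2r$ decreases to $1$, so $\psi(r)\ge1+\log2r$.

(a) Since $|1-e^{i\theta}|\le\theta$, the integral is at least
\[
\frac1\pi\int_0^\pi\arsinh\frac r{4\theta}\,d\theta=\frac r{4\pi}\,\psi\Big(\frac{4\pi}r\Big)\ge\frac r{4\pi}\Big(1+\log\frac{8\pi}r\Big).
\]
The last expression equals $0.336\dots$ and $0.2106\dots$ in the two cases.

(b) After changes of sign, $E$ is $1+x+y-xy$ or $(1+x)(1+y)$. In the first case, concavity gives
\[
\m(E)=h(1+x,1-x)=\frac4\pi\int_0^{\pi/4}\log(2\cos\theta)\,d\theta\ge\frac34\log2>0.5,
\]
and both quantities are at least $\m(E)$.

In the second case $\m(E)=0$. As $|1+x|$ has density $\frac2\pi(4-r^2)^{-1/2}$ on $(0,2)$, the function $|E|$ has density $\pi^{-2}K'(w/4)$ on $(0,4)$. Here
\[
K'(k)=\int_k^1\frac{d\xi}{\sqrt{(1-\xi^2)(\xi^2-k^2)}}\ge\log\frac4k
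\]
is the complementary complete elliptic integral (see \cite[\S19.9]{DLMF} for the inequality). Hence
\[
h(E,1)=\int\log^+\frac1{|E|}\ge\frac1{\pi^2}\int_0^1\log\frac1w\,\log\frac{16}w\,dw=\frac{2+\log16}{\pi^2}>0.48.
\]
Similarly, putting $r=4w$ and integrating by parts,
\[
4\pi^2\,\Phi(E,1)\ge\int_0^{16}\arsinh\frac1r\,\log\frac{64}r\,dr=(1+\log4)\psi(16)+\int_0^{16}\frac{\arsinh r}r\,dr.
\]
We use $\arsinh r\ge r-r^3/6$ on $[0,1]$ and $\arsinh r\ge\log2r$ on $[1,16]$. The right-hand side is then at least $(1+\log4)(1+\log32)+\frac{17}{18}+12\log^22>17.3$, so $\Phi(E,1)>0.438$.
\end{proof}

\section{Polynomials in one and two variables}\label{S3}

\subsection{Comparison with a reciprocal polynomial}
Let $A,B$ be integer polynomials with the same Newton polytope $\Pi$, and suppose that $A$ is reciprocal. Replacing all variables by their squares and multiplying $A$ and $B$ by a common monomial, we may assume that $A^*=\eps A$ with $\eps=\pm1$. This affects neither measures, nor dimensions, nor reciprocity. We then have $\Pi=-\Pi$, and we put
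\begin{equation}\label{notation}
B'=\eps B^*,\qquad C=B-A,\qquad C'=B'-A=\eps C^*.
\end{equation}
Let $\Omega$ be the convex hull of the union of the supports of $C$ and $C'$.

\begin{lm}\label{vertex}
In this situation, suppose that $|A|\ne|B|$ and $h(A,B)\le\mu$. After replacing $B$ by $-B$ if necessary, the following hold.
\begin{enumerate}
\item[(a)] At each vertex of $\Pi$, the polynomials $A,B,B'$ have the same coefficient $\pm1$.
\item[(b)] At each vertex of $\Omega$, one of $C,C'$ has coefficient $\pm1$ and the other has coefficient $0$.
\end{enumerate}
In particular, $B$ is nonreciprocal.
\end{lm}

\begin{proof}
(a) Let $a,b,b'\in\{\pm1\}$ be the coefficients of $A,B,B'$ at a vertex. With $F$ as in Lemma \ref{aux}, we have $\eps F=A^2-BB'$. If $b\ne b'$, then $\eps F$ has a vertex coefficient $2$, contrary to Lemma \ref{aux}(a). If $a=b$ at one vertex and $a=-b$ at another, then $M(A+B)\ge2$ and $M(A-B)\ge2$, again contrary to Lemma \ref{aux}(a).

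(b) Let $\beta,\beta'$ be the coefficients of $C,C'$ at a vertex $q$ of $\Omega$. Choose $u$ such that $\Omega_u=\{q\}$ and $\Pi_u$ is a vertex $p$. By (a), we have $\langle u,q\rangle<\langle u,p\rangle$. Since $\eps F=-A(C+C')-CC'$, the number $\beta+\beta'$ is either zero or, up to sign, a vertex coefficient of $F$. Thus $|\beta+\beta'|\le1$.

If $\beta\ne\beta'$, then Proposition \ref{pick} applied to $B$ and $B'$ gives $\mu\ge\m(B)\ge\varphi(|\beta-\beta'|)$. As $\varphi(2)>0.48$, we get $|\beta-\beta'|\le1$. Therefore $|\beta|+|\beta'|=1$.

Finally, $\Omega$ is not empty since $B\neq A$. If $B$ were reciprocal, (a) would give $B'=B$, which contradicts (b).
\end{proof}

\subsection{Nonreciprocal factors of small measure}

\begin{lm}\label{onevar}
If $A,B$ are integer polynomials in one variable with $|A|\ne|B|$, then $h(A,B)>0.3$. This applies in particular when their spans differ.
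\end{lm}

\begin{proof}
If the spans differ, Lemma \ref{slice}(b) gives $h(A,B)\ge\m(1+s+t)>0.3$. If the spans are equal and both polynomials are reciprocal, Lemma \ref{vertex} gives $h(A,B)>\mu$. Otherwise, \eqref{quadratic} and Theorem \ref{smyth} give $X^2-X>1.75$, so $X>1.9>e^{0.6}$.
\end{proof}

\begin{lm}\label{twovar}
Let $A$ be an integer polynomial in two variables.
\begin{enumerate}
\item[(a)] If $\m(A)\le0.3$, then $A$ has at most one nonreciprocal irreducible factor, counted with multiplicity, and this factor has dimension $1$.
\item[(b)] If $\m(A)<0.28$, then all irreducible factors of $A$ are reciprocal. Hence $A$ is reciprocal, and every integer polynomial $B$ with $|B|=|A|$ satisfies $B\sim A$.
\end{enumerate}
\end{lm}

\begin{proof}
By Theorem \ref{smyth} and Lemma \ref{algebra}(a), it suffices to show that an irreducible nonreciprocal $P$ of dimension $2$ has $\m(P)>0.3$. Suppose not, and let $u\ne0$. Lemma \ref{onevar} gives $|P_u|=|P_{-u}|$, and then Corollary \ref{gain} gives $\m(P_u)<0.28$. By Theorem \ref{smyth} and Lemma \ref{algebra}(a), we obtain $(P^*/P)_u\sim1$.

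Let $V$ be as in Lemma \ref{interior}, and put $Q=V-P$. By Lemma \ref{nested}, there is $u$ such that $Q_u$ has smaller span than $P_u$. Lemma \ref{slice}(b) gives $h(P_u,\tau Q_u)\ge h(1+s,\tau)$ for all $\tau>0$. By Proposition \ref{pick}, \eqref{average} and Lemma \ref{integrals}(a),
\[
\m(P)\ge\Phi(P_u,Q_u)\ge\Phi(1+s,1)>0.33,
\]
which is a contradiction.
\end{proof}

\subsection{Pairs with the same Newton polygon}

\begin{prop}\label{pairs}
Let $A,B$ be integer polynomials in two variables with the same Newton polygon. If $\m(A)<0.28$ and $\dim(B/A)=2$, then $h(A,B)>\mu$.
\end{prop}

\begin{proof}
Suppose that $h(A,B)\le\mu$. By Lemma \ref{twovar}(b), $A$ is reciprocal and $|A|\ne|B|$. So we may use the notation \eqref{notation} and the conclusions of Lemma \ref{vertex}. For $u\ne0$, the polynomials $A_u$ and $B_u$ agree at the vertices. By Lemma \ref{twovar}(b), it follows that $B_u\ne A_u$ implies $|B_u|\ne|A_u|$. The initial forms of $A+zB$ for $(\pm u,0)$ are $A_{\pm u}+zB_{\pm u}$. We distinguish three cases.

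\smallskip
\textit{Case 1: for some $u\neq0$, we have $B_u\ne A_u$ and $B_{-u}\ne A_{-u}$.} By Lemma \ref{onevar}, both initial forms have measure greater than $0.3$. Lemma \ref{algebra}(b) and Corollary \ref{heavy} give $\m(A+zB)>\mu$.

\smallskip
\textit{Case 2: for some $u\neq0$, we have $B_u\ne A_u$ and $B_{-u}=A_{-u}$.} Regard $A_u,B_u$ as polynomials $a,b$ in one variable $\xi$. Lemma \ref{vertex} applies to this pair, with no change of sign. Normalize so that $a^*=\eps_1a$, and put $c=b-a$ and $c'=\eps_1c^*$. Since $|A_{-u}|=|a|$, we have
\[
h(A,B)\ge h\big(a+zb,(1+z)a\big)=\m(U),\qquad U:=(1+z)(1+s)a+zc.
\]
Let $V=\eps_1zsU^*=(1+z)(1+s)a+sc'$. The highest coefficient in $\xi$ of both $U$ and $V$ is the same polynomial $\pm(1+z)(1+s)$. By Lemma \ref{vertex}(b), that of $V-U=sc'-zc$ is $\pm s$ or $\pm z$. Proposition \ref{pick} and Lemma \ref{integrals}(b) give $\m(U)>0.43$.

\smallskip
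\textit{Case 3: $B_u=A_u$ for all $u\ne0$.} Then also $B'_u=A_u$ for all $u\neq0$, so $\Omega$ lies in the interior of $\Pi$. By Lemma \ref{nested}, there is $u$ such that $\Omega_u$ is shorter than $\Pi_u$. We apply Proposition \ref{pick} to $U=A+zB$ and $V=\eps zU^*=zA+B'$, with $v=(u,0)$. This gives
\[
h(A,B)\ge\Phi\big((1+z)A_u,N\big),\qquad N:=(C'-zC)_v .
\]
Let $u'\neq0$ be orthogonal to $u$. In the direction $(u',0)$, the polynomial $(1+z)A_u$ is wider than $N$, and the initial form of $N$ is a signed monomial by Lemma \ref{vertex}(b). Hence Lemma \ref{slice}(b) gives $h((1+z)A_u,\tau N)\ge h((1+z)(1+s),\tau)$. By \eqref{average} and Lemma \ref{integrals}(b), we get $h(A,B)>0.43$.

\smallskip
Each case contradicts $h(A,B)\le\mu$.
\end{proof}

\section{Main results}

We first prove Theorem \ref{main} for $n=3$, by contradiction. Until this is done, $P$ denotes an integer polynomial in three variables such that
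\begin{equation}\label{hyp}
\dim R=3\quad\text{and}\quad\m(P)<\mu,\qquad\text{where }R:=P^*/P.
\end{equation}
The polytope $\Delta=\Delta(P)$ has dimension $3$, and the vertex coefficients of $P$ are $\pm1$.

\subsection{The shape of the Newton polytope}\label{S41}

\begin{lm}\label{symmetric}
Every facet of $\Delta$ is centrally symmetric.
\end{lm}

\begin{proof}
Suppose that the facet $\Delta_v$ is not. Regard $B=P_v$ and $A=P_{-v}$ as polynomials in two variables; we have $h(A,B)<\mu$. For $u\in\R^2\setminus\{0\}$, let $a(u)$ and $b(u)$ be the lengths of $\Delta(A)_u$ and $\Delta(B)_u$. Put $\delta=\omega_B-\omega_A$.

If $\delta(u)\ne0$, then the four numbers $a(\pm u),b(\pm u)$ are equal. Indeed, otherwise Lemma \ref{slice}(b), applied with $u$ or $-u$, gives $h(A,B)\ge\m(F_1+sF_2+tF_3)$ for integer polynomials $F_i$ in one variable whose spans are not all equal. By Lemma \ref{slice}(c), this measure is at least $\log2$, or $\mu$, or $h(E,1)$ with $E$ as in Lemma \ref{integrals}(b). All three are impossible.

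The gradient of the piecewise linear function $\omega_A$ jumps across the ray through $u$ by $a(u)+a(-u)$, and likewise for $B$. So $\delta$ is locally linear wherever it is nonzero. Since $\Delta(B)$ is not symmetric and its edge vectors sum to zero, there are two independent vectors $u$ with $b(u)\ne b(-u)$. The function $\delta$ vanishes on the two lines that they span. On a segment joining the two sides of one of the four resulting sectors, $\delta$ vanishes at the ends and is locally affine wherever it is nonzero. Therefore $\delta=0$ identically.

Now fix $u$ with $b(u)\ne b(-u)$. Lemma \ref{onevar} gives $\m(B)>0.3$, so $\m(A)<0.28$ by Corollary \ref{heavy}. Thus $|A|\ne|B|$, and $A$ is reciprocal by Lemma \ref{twovar}. As $\delta=0$, we get
\[
a(u)=a(-u)=\tfrac12\big(b(u)+b(-u)\big),
\]
and this differs from both $b(u)$ and $b(-u)$. We also have $\dim(B/A)=2$, because factors of dimension at most $1$ do not contribute to $b(u)-b(-u)$ or to $a(u)-a(-u)$.

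Since $\delta(u)=0$, the polynomials $A_u+zB_u$ and $A_{-u}+zB_{-u}$ are opposite initial forms of $A+zB$. Both have measure greater than $0.3$, by Lemma \ref{onevar}. Lemma \ref{algebra}(b) and Corollary \ref{heavy} now give $h(A,B)>\mu$, a contradiction.
\end{proof}

By a theorem of Alexandrov (see \cite{She67}), a $3$-polytope with centrally symmetric facets is a zonotope, that is, a sum of segments. So opposite faces of $\Delta$ are translates of each other. Moreover, any two parallel edges are joined by a chain of parallel edges in which consecutive ones are opposite sides of a facet.

\subsection{The moduli of the initial forms}

\begin{lm}\label{edges}
The initial forms of $P$ on parallel edges of $\Delta$ have the same modulus.
\end{lm}

\begin{proof}
Otherwise, there is a facet $\Delta_v$ such that $B=P_v$ satisfies $|B_u|\ne|B_{-u}|$ for some $u$. Lemma \ref{onevar} gives $\m(B)>0.3$. By Corollary \ref{heavy}, the polynomial $A=P_{-v}$ has $\m(A)<0.28$. It is therefore reciprocal, and $|A_u|=|A_{-u}|$.

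By Proposition \ref{pairs}, we have $\dim(B/A)\le1$. The two initial forms $(B/A)_{\pm u}$ are then either both equal to $B/A$, or both monomials with coefficient $\pm1$. In either case $|B_u|=|B_{-u}|$, a contradiction.
\end{proof}

\begin{lm}\label{faces}
For all $v\ne0$, we have $|P_v|=|P_{-v}|$ and $\m(P_v)<0.3$.
\end{lm}

\begin{proof}
The second assertion follows from the first by Corollary \ref{heavy}. The first is clear for vertices, and it follows from Lemma \ref{edges} for edges. So let $B=P_v$ and $A=P_{-v}$ correspond to facets, and suppose that $F=AA^*-BB^*\ne0$.

If $\dim(B/A)\le1$, then $B/A=B_u/A_u$ for some $u\neq0$, and this has modulus $1$ by Lemma \ref{edges}. Hence $\dim(B/A)=2$. Proposition \ref{pairs} and Corollary \ref{heavy} then show that
\[
0.28\le\m(A)<0.3,\qquad0.28\le\m(B)<0.3 .
\]
By Lemma \ref{vertex}, one of the two polynomials, say $B$, is nonreciprocal. By Lemma \ref{twovar}, it has a nonreciprocal irreducible factor $D$ of dimension $1$. We claim that $\m(F)\ge\m(D)>0.28$. This will contradict Lemma \ref{aux}(c).

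Choose $u\ne0$ with $D_u=D$. Then $D$ divides $B_u$ and $B_{-u}$. Since $|A_u|=|B_u|$, some $D_0\in\{D,D^*\}$ divides $A_u$, and by Lemma \ref{twovar} it is the only nonreciprocal irreducible factor of $A_u$. Consider
\[
T:=A_u\,(A^*)_u-B_u\,(B^*)_u .
\]
The second term is divisible by $DD^*$. If $T\ne0$, then $F_u=T$ is divisible by $D_0$, and the claim follows.

If $T=0$, then $D_0^*$ divides $(A^*)_u$ but not $A_u$, so $A$ is nonreciprocal. Write $A=D_1A_1$, with $D_1$ irreducible, nonreciprocal and of dimension $1$. As $\m(A_1)<0.02$, the polynomial $D_0$ does not divide $(A_1)_u$. So it divides $(D_1)_u$, which forces $D_1\sim D_0$. Then $D$ divides both $AA^*$ and $BB^*$, hence $F$, and the claim follows again.
\end{proof}

\subsection{Proof of Theorem \ref{main}}\label{S43}
We keep the assumption \eqref{hyp}. By Lemmas \ref{faces}, \ref{algebra}(a) and \ref{twovar}, for each $v\ne0$ we have either $R_v\sim1$, or $R_v\sim D^*/D$ with $D$ a nonreciprocal irreducible factor of $P_v$ of dimension $1$. In particular $\dim R_v\le1$.

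Suppose first that the second possibility occurs. Say that $\rho:=R_{v_0}\sim D^*/D$, where $D$ is a polynomial in the monomial $x^e$ and $v_0\in e^\perp$. Let $v,v'\in e^\perp\setminus\{0\}$, with $v'$ close to $v$, so that $R_{v'}=(R_v)_{v'}$. If $R_v=\rho$, then $R_{v'}=\rho$. The converse also holds, since $\dim R_v\le1$ and $\rho$ is not a monomial. By connectedness, $R_v=\rho$ for all $v\in e^\perp\setminus\{0\}$.

Consider the integer polynomials $U=\rho DP$, $V=DP^*$ and $Q=V-U\ne0$. We have $|U|=|V|$, and $U_v=V_v$ for all $v\in e^\perp\setminus\{0\}$. So the image of $\Delta(Q)$ in the plane $\R^3/\R e$ lies in the interior of the image of $\Delta(U)$. By Lemma \ref{nested}, there is a basis $v,u$ of $e^\perp$ with $\omega_{U_v}(u)>\omega_{Q_v}(u)$.

Put $U_\pm=(U_v)_{\pm u}$ and $Q_+=(Q_v)_u$. Then $U_\pm\sim D^*\,(P_v)_{\pm u}$. Here $(P_v)_{\pm u}$ are divisible by $D$, and they are initial forms of $P$ on edges parallel to $e$. By Lemmas \ref{edges} and \ref{faces},
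\[
|U_+|=|U_-|,\qquad \m(D)+0.28<\m(U_+)<0.6 .
\]
Lemma \ref{slice}(b) therefore gives $h(U_v,\tau Q_v)\ge h((1+s)U_+,\tau Q_+)$. We apply Proposition \ref{pick}, then \eqref{average}, then Jensen's inequality for each fixed $s$, and we find
\[
\m(P)+\m(D)=\m(U)\ge\Phi\big((1+s)U_+,Q_+\big)\ge\m(U_+)+\int\varphi\Big(\frac{e^{-0.6}}{|1+s|}\Big).
\]
By Lemma \ref{integrals}(a), we get $\m(P)>0.28+0.21>\mu$, a contradiction.

Hence $R_v\sim1$ for all $v\ne0$. Let $V$ be as in Lemma \ref{interior}, and now put $Q=V-P$. By Lemma \ref{nested}, there is a facet $\Delta_v$ whose relative interior contains a translate of $\Delta(Q_v)$. Regard $B=P_v$ and $N=Q_v$ as polynomials in two variables. Then $B$ is wider than $N$ in every direction. By Lemma \ref{nested} again, there is $u$ such that $N_u$ has smaller span than $B_u$. The spans of $B_u$ and $B_{-u}$ are equal by Lemma \ref{symmetric}. So Lemma \ref{slice}(b) and (c) give
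\[
h(B,\tau N)\ge\m(B_u+sB_{-u}+\tau tN_u)\ge h(E,\tau),
\]
where $E=\pm1\pm s\pm s'\pm ss'$ does not depend on $\tau$. By Proposition \ref{pick}, \eqref{average} and Lemma \ref{integrals}(b),
\[
\m(P)\ge\Phi(B,N)\ge\Phi(E,1)>0.43>\mu .
\]
This contradicts \eqref{hyp}, and proves the general statement of Theorem \ref{main} for $n=3$.

Now let $P$ be an integer polynomial in $n>3$ variables such that $R=P^*/P$ has dimension at least $3$. Choose $v_1\in\Z^n$ such that $P_{v_1}$ and $P_{-v_1}$ are single terms. We can expand $R/R_{v_1}=1+\sum c_bx^b$, where $\langle v_1,b\rangle<0$ and there are finitely many terms for each value of $\langle v_1,b\rangle$. Since $\dim R\ge3$, there are independent exponents $b_1,b_2,b_3$ with $c_{b_i}\ne0$. Choose $v_2,v_3\in\Z^n$ with $\det(\langle v_i,b_j\rangle)\ne0$, and define
\[
\pi_N:\Z^n\to\Z^3,\qquad\pi_N(a)=\Big(\langle v_1,a\rangle,\ \langle v_2,a\rangle,\ \langle v_3,a\rangle+\sum_{i=1}^na_iN^i\Big).
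\]
Let $P_N$ be obtained from $P$ by the substitution $x^a\mapsto x^{\pi_N(a)}$. For large $N$, the vectors $\pi_N(b_i)$ are independent and $\pi_N$ is injective on any given finite set. So the three corresponding terms survive in the expansion of $P_N^*/P_N$, which therefore has dimension $3$. Thus $\m(P_N)\ge\mu$.

The Haar measures of the corresponding subtori converge weakly to that of the $n$-torus, and $\log|P|$ is upper semicontinuous and bounded above. Hence $\m(P)\ge\limsup\m(P_N)\ge\mu$. Finally, if $P$ is irreducible and nonreciprocal, then $\dim(P^*/P)=\dim\Delta(P)$, which gives the first statement of the theorem. \hfill\qedsymbol

\subsection{Sequences of bounded measure}\label{S44}
For a homomorphism $\pi:\Z^k\to\Z^d$, write $\pi F$ for the image of $F$ under $x^a\mapsto x^{\pi(a)}$. Let $\kappa(\pi)\le\infty$ be the least norm of a nonzero vector in $\ker\pi$. We use the following two theorems, which concern homomorphisms $\pi:\Z^k\to\Z$.
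\begin{enumerate}
\item[(L)] (Lawton \cite{Law83}) For a fixed $F$, we have $\m(\pi F)\to\m(F)$ as $\kappa(\pi)\to\infty$.
\item[(BZ)] (Bombieri--Zannier, see \cite[Appendix]{Sch00}) Let $F_1,F_2$ be coprime integer polynomials. If $\kappa(\pi)$ is large enough in terms of $F_1$ and $F_2$, then every common zero of $\pi F_1$ and $\pi F_2$ in $\C^\times$ is a root of unity.
\end{enumerate}
Define $\iota_N:\Z^d\to\Z$ by $\iota_N(a)=\sum a_iN^i$. For every $\pi:\Z^k\to\Z^d$, we have $\kappa(\iota_N\pi)\to\kappa(\pi)$ as $N\to\infty$. Let $\|U\|_1$ be the sum of the moduli of the coefficients of $U$.

The proof of the next lemma combines Minkowski's theorem with \v Sid\'ak's inequality, a device that we take from Gluskin \cite{Glu89}. The inequality \cite{Sid67} states that $\Pr(|X_i|\le c_i\text{ for all }i)\ge\prod_i\Pr(|X_i|\le c_i)$ for every centred Gaussian vector $(X_i)$.

\begin{lm}\label{short}
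For every $C\ge1$ there is $C_1$ with the following property. If $P$ is an integer polynomial in $d$ variables with $M(P)\le C$, then there are integer polynomials $U,V$ with $UP^*=VP$ and $\|U\|_1+\|V\|_1\le C_1$.
\end{lm}

\begin{proof}
Suppose first that $d=1$. Let $p\in\R[x]$ have the same modulus as $P$ and no zero in $|x|<1$, so that $|p(0)|\le C$. The Laurent series $f=P^*/p$ and $g=P/p$ at $0$ satisfy $\sum f_i^2=\sum g_i^2=1$. If $U,V$ have integer coefficients and $UP^*\ne VP$, then the lowest coefficient of $Uf-Vg$ has modulus at least $1/C$. Put $\eps=1/(3C)$. It suffices to find $(U,V)\ne(0,0)$ of bounded norm such that all coefficients of $Uf-Vg$ are at most $2\eps$ in modulus.

There is an absolute constant $c\in(0,1)$ such that a centred Gaussian variable $X$ of variance $\sigma^2$ satisfies
\[
\Pr(|X|\le\eps)\ge e^{-\sigma^2/(c\eps^2)},\qquad\text{and}\qquad\Pr(|X|\le\eps)\ge c\eps/L\quad\text{if }L\ge1,\ \sigma^2\le2L^2 .
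\]
We take $L=10/(c\eps)$ and $\eta=c\eps^2/(3L^2)$.

Every $T\subset\Z$ with $|T|\le r$ admits a nonempty finite $S\subset\Z$ such that $|(S+i)\setminus S|\le\eta|S|$ for all $i\in T$, with $|S|$ bounded by a number $K(r)$ depending only on $r$ and $\eta$. Indeed, the increasing sets $S_l=\{\sum_{i\in T}n_ii:0\le n_i\le l\}$ have at most $(l+1)^r$ elements. So $|S_{l+1}|\le(1+\eta)|S_l|$ for some bounded $l$, and we take $S=S_l$.

Define $\delta_0=1$ and $\delta_{j+1}=\min\big(\delta_j,\ \eps/(2LK(2\delta_j^{-2}))\big)$. For some $j\le2/\eta$, the coefficients of $f$ and $g$ with modulus in $(\delta_{j+1},\delta_j]$ have sum of squares at most $\eta$. Let $T=\{i:\max(|f_i|,|g_i|)>\delta_j\}$, which has at most $2\delta_j^{-2}$ elements, and choose $S$ as above. Let $\tilde f,\tilde g$ be obtained from $f,g$ by deleting the coefficients of modulus at most $\delta_{j+1}$.

Consider the symmetric convex body $\mathcal K\subset\R^{2|S|}$ of real pairs $(U,V)$, supported on $S$, such that the coefficients of $U,V$ are at most $L$ in modulus and those of $W=U\tilde f-V\tilde g$ are at most $\eps$. Give $U,V$ independent centred Gaussian coefficients of variance $L^2$. The variances $\sigma_l^2$ of the coefficients $W_l$ satisfy $\sigma_l^2\le2L^2$ and
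\[
\sum_{l\notin S}\sigma_l^2=L^2\sum_i(\tilde f_i^2+\tilde g_i^2)\,|(S+i)\setminus S|\le3\eta L^2|S|=c\eps^2|S| .
\]
The Gaussian density is at most $(2\pi L^2)^{-|S|}$. So \v Sid\'ak's inequality gives
\[
\operatorname{vol}\mathcal K\ge\Big(2\pi L^2\cdot\frac14\cdot\frac{c\eps}L\cdot e^{-1}\Big)^{|S|}=(5\pi/e)^{|S|}>2^{2|S|}.
\]
By Minkowski's theorem, $\mathcal K$ contains a nonzero integer point $(U,V)$. Its norm is at most $2L|S|$, which is bounded in terms of $C$. The coefficients of $Uf-Vg$ are at most $\eps+2L|S|\delta_{j+1}\le2\eps$, as required.

For $d>1$, we apply this to $\iota_NP$, which satisfies $M(\iota_NP)\le2C$ for large $N$ by (L). We obtain a vanishing sum of boundedly many terms $\pm x^l\iota_NP^*$ and $\pm x^l\iota_NP$. In a minimal vanishing subsum, any two terms are joined by a chain of terms with overlapping supports. After division by a power of $x$, all its exponents $l$ are therefore of the form $\iota_N(a)$, with $a$ bounded in terms of $P$ and $C$. For large $N$, this relation lifts to $d$ variables.
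\end{proof}

Let $\Fcal$ be the set of integer polynomials $F$, in any number of variables, that are coprime to $F^*$. For $F\in\Fcal$, we have $\dim(F^*/F)=\dim F$.

\begin{prop}\label{limit}
Let $P_1,P_2,\dots\in\Fcal$ have dimension $d$. Suppose that the numbers $\m(P_j)$ are distinct and converge. Then their limit is $\m(F)$ for some $F\in\Fcal$ with $\dim F>d$.
\end{prop}

\begin{proof}
We may regard the $P_j$ as polynomials in $d$ variables. Let $U_jP_j^*=V_jP_j$ be as in Lemma \ref{short}. After passing to a subsequence, the lists of nonzero coefficients of $U_j$ and $V_j$ do not depend on $j$. Thus $U_j=\pi_jU$ and $V_j=\pi_jV$, for fixed linear forms $U,V$ and homomorphisms $\pi_j:\Z^k\to\Z^d$.

If a primitive vector lies in infinitely many of the kernels, we pass to these indices and to the quotient lattice. After finitely many such steps, we have $\kappa(\pi_j)\to\infty$. From $|U_j|=|V_j|$ we then get $|U|=|V|$. By Lemma \ref{algebra}(a), we have $V/U\sim F^*/F$ with $F\in\Fcal$. Hence $P_j^*/P_j\sim\pi_jF^*/\pi_jF$ for large $j$. As $P_j\in\Fcal$, it follows that $\pi_jF=P_jG_j$, where $G_j$ also divides $\pi_jF^*$.

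Let $j$ be large, and let $N$ be large in terms of $j$. By (BZ), all zeros of $\iota_NG_j$ are roots of unity. This polynomial is primitive, since $F$ is, so its measure is $0$. By (L), we get $\m(G_j)=0$. Using (L) again, we obtain $\m(P_j)=\m(\pi_jF)\to\m(F)$.

Finally, $\dim\pi_jF\ge\dim P_j=d$. If $\dim F\le d$, then $\pi_j$ is injective on the lattice generated by the differences of the exponents of $F$. This gives $\m(P_j)=\m(\pi_jF)=\m(F)$ for all large $j$, contrary to the assumption.
\end{proof}

\subsection{Proof of Theorem \ref{derived}}\label{S45}
By Proposition \ref{limit} with $d=1$, every element of $\Lcal'$ is the measure of some $F\in\Fcal$ with $\dim F\ge2$. If this element is less than $\mu$, then $\dim F=2$ by Theorem \ref{main}. By Proposition \ref{limit} with $d=2$, an element of $\Lcal''$ less than $\mu$ would then be the measure of some $F\in\Fcal$ with $\dim F\ge3$. Theorem \ref{main} excludes this, so $\Lcal''\subset[\mu,\infty)$.

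It remains to show that $\mu\in\Lcal''$. For $n\ge2$, consider the irreducible nonreciprocal polynomial
\[
G_n=y+1+x+\dots+x^{n-1}.
\]
We have $\m(G_n)=h(1-x,1-x^n)>0.3$ by Lemma \ref{onevar}, while $\mu=h(1-x,1-y)$. We will show that $\m(G_n)$ tends to $\mu$ strictly from below, and that $\m(G_n)\in\Lcal'$.

Let $\chi_\theta$ be the indicator function of the arc $\{e^{i\alpha}:|\alpha|<\theta\}$. For $|x|=|y|=1$, we have
\[
\log\max(|1-x|,|1-y|)=\log2-\frac12\int_0^\pi\cot(\theta/2)\,\chi_\theta(x)\chi_\theta(y)\,d\theta .
\]
The Fourier coefficient of $\chi_\theta$ of index $j\ne0$ is $\sin(j\theta)/(\pi j)$. So Parseval's formula gives
\[
\mu-\m(G_n)=\frac1{\pi^2n}\sum_{j\ge1}\frac1{j^2}\int_0^\pi\cot(\theta/2)\sin(j\theta)\sin(jn\theta)\,d\theta .
\]
Since $\int_0^\pi|\cot(\theta/2)\sin j\theta|\,d\theta=O(\log2j)$, the interchange of sum and integral is justified, and $\m(G_n)\to\mu$. Moreover,
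\[
\cot(\theta/2)\sin j\theta=1+2\sum_{k=1}^{j-1}\cos k\theta+\cos j\theta,\qquad
\int_0^\pi\cos(k\theta)\sin(l\theta)\,d\theta=\frac{l\,(1-(-1)^{k+l})}{l^2-k^2}\quad(l>k\geq0).
\]
So every term of the series is nonnegative, and the term $j=1$ is positive. Hence $\m(G_n)<\mu$.

Now fix $n$. For a prime $p$ and a large integer $l$ prime to $p$, put $H_{p,l}=G_n(x^p,x^l)$. By (L), we have $\m(H_{p,l})\to\m(G_n)$ as $l\to\infty$. By (BZ), the reciprocal irreducible factors of $H_{p,l}$ are cyclotomic for large $l$. Since $0<\m(H_{p,l})<0.56$, Theorem \ref{smyth} shows that there is exactly one other irreducible factor. Thus $\m(H_{p,l})\in\Lcal$.

Suppose that $\m(G_n)\notin\Lcal'$. Then for every $p$ there is $l$ such that $\beta:=M(G_n)$ equals $M(H_{p,l})$. So $\beta$ is, up to sign, a product of roots of the monic polynomial $H_{p,l}$. This polynomial is separable modulo $p$, because its constant term is $1$ and its derivative is congruent to $lx^{l-1}$. Hence $\beta$ is an algebraic integer, and $\Q(\beta)$ is unramified at every prime. By Minkowski's theorem on discriminants, $\beta\in\Z$. This is impossible, since $1<\beta<e^\mu<2$.

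Therefore $\m(G_n)\in\Lcal'$ for all $n\ge2$, and $\mu\in\Lcal''$. \hfill\qedsymbol

\section{Examples}\label{S5}

In this section, we illustrate the role of the hypotheses of Theorem \ref{main}.

\medskip
a) Equality holds for every polynomial $\pm x^{a_0}\pm x^{a_1}\pm x^{a_2}\pm x^{a_3}$ with affinely independent exponents. The polynomials $G_n$ of Section \ref{S45} show that in dimension $2$ there are infinitely many smaller measures of irreducible nonreciprocal polynomials.

\medskip
b) The polynomial $P=(1+x+y)(1+z)$ is nonreciprocal and has dimension $3$, but $\m(P)=\m(1+x+y)<\mu$. Here $\dim(P^*/P)=2$. So for reducible polynomials the condition has to be placed on $P^*/P$, and not on the Newton polytope.

\medskip
c) Theorem \ref{main} does not extend to reciprocal polynomials. Consider
\[
P=x+\frac1x+y+\frac1y+z+\frac1z .
\]
It is irreducible, since its Newton polytope is an octahedron with primitive edges. On the torus, $P=2|x+y+z|\cos\theta$, where the argument $\theta$ of $x+y+z$ is uniformly distributed and independent of the modulus. Hence $\m(P)=\m(1+x+y)<\mu$.

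\medskip
d) In dimension $4$, the natural candidate for the least measure is $\m(1+x_1+x_2+x_3+x_4)=0.544\dots$ Our inequalities do not reach this value: with $c=\mu$, Corollary \ref{gain} gives only $0.532\dots$ We do not determine the least measure in dimension $4$ or more, nor the least elements of the higher derived sets of $\Lcal$.

\begin{thebibliography}{Smy81b}

\bibitem[Ber92]{Ber92} M.-J. Bertin, A. Decomps-Guilloux, M. Grandet-Hugot, M. Pathiaux-Delefosse and J.-P. Schreiber, \textit{Pisot and Salem numbers}, Birkh\"auser, Basel, 1992.

\bibitem[Boy81]{Boy81} D. W. Boyd, \textit{Speculations concerning the range of Mahler's measure}, Canad. Math. Bull. \textbf{24} (1981), 453--469.

\bibitem[BM05]{BM05} D. W. Boyd and M. J. Mossinghoff, \textit{Small limit points of Mahler's measure}, Experiment. Math. \textbf{14} (2005), 403--414.

\bibitem[DD04]{DD04} J. D. Dixon and A. Dubickas, \textit{The values of Mahler measures}, Mathematika \textbf{51} (2004), 131--148.

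\bibitem[DLMF]{DLMF} \textit{NIST Digital Library of Mathematical Functions}, \url{https://dlmf.nist.gov}.

\bibitem[Glu89]{Glu89} E. D. Gluskin, \textit{Extremal properties of orthogonal parallelepipeds and their applications to the geometry of Banach spaces}, Math. USSR-Sb. \textbf{64} (1989), 85--96.

\bibitem[Law83]{Law83} W. M. Lawton, \textit{A problem of Boyd concerning geometric means of polynomials}, J. Number Theory \textbf{16} (1983), 356--362.

\bibitem[Sch73]{Sch73} A. Schinzel, \textit{On the product of the conjugates outside the unit circle of an algebraic number}, Acta Arith. \textbf{24} (1973), 385--399.

\bibitem[Sch00]{Sch00} A. Schinzel, \textit{Polynomials with special regard to reducibility}, with an appendix by U. Zannier, Cambridge University Press, 2000.

\bibitem[She67]{She67} G. C. Shephard, \textit{Polytopes with centrally symmetric faces}, Canad. J. Math. \textbf{19} (1967), 1206--1213.

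\bibitem[\v Sid67]{Sid67} Z. \v Sid\'ak, \textit{Rectangular confidence regions for the means of multivariate normal distributions}, J. Amer. Statist. Assoc. \textbf{62} (1967), 626--633.

\bibitem[Smy71]{Smy71} C. J. Smyth, \textit{On the product of the conjugates outside the unit circle of an algebraic integer}, Bull. London Math. Soc. \textbf{3} (1971), 169--175.

\bibitem[Smy81a]{Smy81a} C. J. Smyth, \textit{A Kronecker-type theorem for complex polynomials in several variables}, Canad. Math. Bull. \textbf{24} (1981), 447--452.

\bibitem[Smy81b]{Smy81b} C. J. Smyth, \textit{On measures of polynomials in several variables}, Bull. Austral. Math. Soc. \textbf{23} (1981), 49--63.

\bibitem[Smy08]{Smy08} C. J. Smyth, \textit{The Mahler measure of algebraic numbers: a survey}, in: Number theory and polynomials, London Math. Soc. Lecture Note Ser. \textbf{352}, Cambridge University Press, 2008, 322--349.

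\bibitem[Zag93]{Zag93} D. Zagier, \textit{Algebraic numbers close to both $0$ and $1$}, Math. Comp. \textbf{61} (1993), 485--491.

\end{thebibliography}

\end{document}
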